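\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\pp}{\partial_+}
\newcommand{\pn}{\partial_-}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}

\title[Large shock-free periodic solutions]{Large shock-free periodic solutions of the compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In one space dimension, every nonconstant periodic flow of an isentropic gas develops a singularity. For the full Euler equations, a compression that is strong compared with the variation of the entropy does the same, and the known non-stationary periodic flows without shocks have small amplitude. It is natural to ask whether a large amplitude by itself forces a shock. We show that it does not. For every adiabatic exponent $\gamma>1$ and every $A>1$, we construct a real-analytic solution, periodic in space and time, in which every gas particle is compressed by a factor of at least $A$ in each period. The solutions are close to large oscillations of a heavy layer of gas between two light ones. The proof solves a quasilinear small divisor problem by Newton's method in characteristic coordinates, at a fixed, badly approximable rotation number.
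\end{abstract}

\maketitle

\section{Introduction}

A plane motion of an inviscid gas is governed, in the mass coordinate $x$, by
\begin{align}
\tau_t-u_x&=0,\label{e1}\\
u_t+p_x&=0,\label{e2}\\
\Big(\frac12u^2+\mathcal E\Big)_t+(up)_x&=0.\label{e3}
\end{align}
Here $\tau$ is the specific volume, $u$ the velocity, $p$ the pressure and $\mathcal E$ the internal energy. We consider a polytropic gas with entropy $S$:
\begin{equation}\label{eos}
p=Ke^{S/c_v}\tau^{-\gamma},\qquad \mathcal E=\frac{p\tau}{\gamma-1},\qquad \gamma>1,\quad K,c_v>0.
\end{equation}
For classical solutions, \eqref{e3} may be replaced by $S_t=0$.

The theorems of Lax \cite{Lax}, John \cite{John} and Liu \cite{Liu} show that small compressive waves steepen and break. Chen, Pan and Zhu \cite{CPZ} asked how much of this survives for large data. For constant entropy they proved that a classical solution is global exactly when its data contain no compression. In particular, every nonconstant periodic solution breaks down. For variable entropy, extending work of Chen, Young and Zhang \cite{CYZ}, they proved blowup when the compression exceeds a threshold that involves two derivatives of $S$. They also observed that some threshold is needed, because stationary solutions contain weak compressions. Further shock-free flows were found by Chen and Young \cite{CY} and by Chen, Chen and Zhu \cite{CCZ}.

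Periodic data are the hardest test, since waves cannot escape and the gas has no room to expand. The weakly nonlinear theory of Majda, Rosales and Schonbek \cite{MRS} and Pego \cite{Pego}, and the computations of LeVeque and Yong \cite{LY} for layered media, suggested that repeated reflection can balance steepening. Temple and Young \cite{TY} developed a theory of exact time-periodic solutions that bifurcate from a stationary state. To our knowledge, all previous constructions of non-stationary shock-free periodic solutions of \eqref{e1}--\eqref{eos} have small amplitude. This leaves open the possibility that every sufficiently large oscillation produces a shock.

The main purpose of this paper is to rule out that possibility. For every $\gamma>1$ and $A>1$ we find a real-analytic solution, periodic in $x$ and $t$ and away from vacuum, in which the density of \emph{every} particle varies by a factor of at least $A$. The precise statement is Theorem \ref{main}. The entropy profile is part of the construction, and its oscillation is large.

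The solutions come from a simple picture. A layer of heavy gas between two layers of light gas moves like a piston between two springs, and the piston can oscillate with any amplitude. The difficulty is that each layer also carries infinitely many sound modes. They can resonate with the piston, and the nonlinearity that drives them is not small. Three observations make the problem tractable.
\begin{enumerate}
\item The piston motion can be corrected so that the error is smaller than any given power of the density ratio $\eps$. We can therefore afford any fixed power of $1/\eps$ in the linear estimates.
\item In characteristic coordinates the linearized operator is a constant coefficient wave operator plus a large potential. For some values of $\eps$ it has a \emph{bounded} inverse on $L^2$ (Proposition \ref{gap}).
\item If the rotation number of the characteristics is held fixed, this property is stable. The parameter is chosen once, and none is excluded during the iteration.
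\end{enumerate}

Several tools are borrowed. Newton's method for periodic solutions of wave equations was developed by Craig and Wayne \cite{CW}, and approximate inverses by Zehnder \cite{Zeh}. Plotnikov and Toland \cite{PT} straightened the principal part of a linearized quasilinear problem in their work on water waves. The use of monotone eigenvalues follows Berti and Bolle \cite{BB}. Badly approximable frequencies were used for small solutions of semilinear equations by Bambusi \cite{Bam}, and our nested intervals are in the spirit of Schmidt \cite{Sch}. We use none of their theorems, and give the proofs in full.

In three dimensions, small localized irrotational disturbances of a constant state always form shocks; see Klainerman, Wang, Yang and Yu \cite{KWYY}. Our solutions, viewed as plane waves, are not localized, and their entropy is far from constant.

\section{A gas with heavy and light layers}

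In this section we state the main result, describe the limit from which the solutions arise, and construct approximate solutions.

\begin{theorem}\label{main}
Let $\gamma>1$ and $A>1$. There is a real-analytic solution $(\tau,u,S)$ of \eqref{e1}--\eqref{eos} on $\mathbb R^2$, periodic in $x$ and in $t$, with $\tau>0$, such that
\[
\max_t\tau(x,t)\ge A\,\min_t\tau(x,t)\qquad\text{for every }x\in\mathbb R.
\]
Moreover, for some $x$ the oscillation of $u(x,\cdot)$ is at least $A$ times the maximum of the sound speed $\sqrt{\gamma p\tau}\,(x,\cdot)$.
\end{theorem}

\subsection{A change of variables}

Put
\[
v(p)=p^{-1/\gamma},\qquad g(p)=-v'(p)>0.
\]
Let $k(z)$ and $\mu(z)$ be positive, even and $2\pi$-periodic. Define $x$, $S$ and $\tau$ by
\begin{equation}\label{change}
dx=\mu\,dz,\qquad Ke^{S/c_v}=(k/\mu)^\gamma,\qquad \tau=(k/\mu)\,v(p).
\end{equation}
Then \eqref{eos} holds, and \eqref{e1}--\eqref{e3} become
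\begin{equation}\label{sys}
k\,v(p)_t=u_z,\qquad \mu u_t=-p_z.
\end{equation}
We look for $p=\varphi_t$ and $u=-\varphi_z/\mu$, so that \eqref{sys} reduces to
\begin{equation}\label{F}
F:=(\varphi_z/\mu)_z+k\,v(\varphi_t)_t=0.
\end{equation}
The linearization of $F$ with respect to $\varphi$ is
\begin{equation}\label{cL}
\cL\psi=(\psi_z/\mu)_z-\big(k\,g(p)\psi_t\big)_t.
\end{equation}

Let $\T^2=(\mathbb R/2\pi\mathbb Z)^2$. A function on $\T^2$ has \emph{type} $(-,+)$ if it is odd in the first variable and even in the second. The other types are defined in the same way. The time variable is written first, and $\|\cdot\|$ is the norm of $L^2(\T^2)$.

\subsection{The piston limit}

A piston of mass $m$ in a closed tube of length $2\ell$ obeys
\begin{equation}\label{piston}
mX''=p_--p_+,\qquad p_\mp=(\ell\pm X)^{-\gamma},\qquad X(0)=\alpha\ell,\quad X'(0)=0,
\end{equation}
where $0<\alpha<1$. The solution is even and periodic, and oscillates between $\pm\alpha\ell$. Let $T(\ell,\alpha)$ be its least period, and $P(\ell,\alpha)$ the common time average of $p_-$ and $p_+$.

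\begin{assumption}\label{nd}
The map $(\ell,\alpha)\mapsto(T,P)$ has nonzero Jacobian at $(1,\alpha)$.
\end{assumption}

\begin{lemma}\label{generic}
Assumption \ref{nd} does not depend on $m$, and it holds for all $\alpha$ outside a discrete subset of $(0,1)$.
\end{lemma}

\begin{proof}
By scaling, $T=m^{1/2}\ell^{(\gamma+1)/2}T_1(\alpha)$ and $P=\ell^{-\gamma}P_1(\alpha)$, with $T_1$ and $P_1$ analytic. The Jacobian vanishes exactly at the critical points of $T_1P_1^\beta$, where $\beta=\frac{\gamma+1}{2\gamma}\in(\frac12,1)$. It suffices to show that this function is not constant.

Take $m=\ell=1$ and let $w=\max|X'|$. By conservation of energy, $w\to\infty$ as $\alpha\to1$. Clearly $T_1\ge4\alpha/w$. Since $X''\le p_-$ and $X'$ rises from $-w$ to $w$ in each period, $T_1P_1\ge2w$. Hence
\[
T_1P_1^\beta=T_1^{1-\beta}(T_1P_1)^\beta\ge(4\alpha)^{1-\beta}2^\beta w^{2\beta-1}\to\infty.\qedhere
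\]
\end{proof}

From now on we fix $\ell=1$ and an $\alpha$ satisfying Assumption \ref{nd}. We choose $m$ so that $T=2\pi$, and write $\bar p=P$. Choose smooth, even, $2\pi$-periodic functions $k_0,\mu_0\ge0$ such that, within $[0,\pi]$,
\begin{gather*}
\operatorname{supp}k_0\subset[0,1)\cup(2,\pi],\qquad \operatorname{supp}\mu_0\subset(1,2),\\
\int_0^1k_0=\int_2^\pi k_0=1,\qquad\int_1^2\mu_0=m.
\end{gather*}
For $0\le z\le\pi$ set
\begin{equation}\label{p0}
p_0=p_-+\frac{p_+-p_-}{m}\int_0^z\mu_0,\qquad
u_0=X'(t)\min\Big\{\int_0^zk_0,\ \int_z^\pi k_0\Big\}.
\end{equation}
Extend $p_0$ evenly and $u_0$ oddly in $z$, and put $\varphi_0=\int_0^tp_0$. These functions are smooth, $\varphi_0-\bar pt$ has type $(-,+)$, and
\begin{equation}\label{limit}
\partial_zu_0-k_0\,v(p_0)_t=0,\qquad \partial_z\varphi_0+\mu_0u_0=0.
\end{equation}
This is not a gas flow, because $k_0\mu_0=0$. We shall prove that it is a limit of gas flows.

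\begin{theorem}\label{precise}
For every $\kappa>0$ there are positive even trigonometric polynomials $k,\mu$ and a real-analytic solution $(p,u)$ of \eqref{sys} on $\T^2$, with $p>0$ of type $(+,+)$ and $u$ of type $(-,-)$, such that
\[
|k-k_0|+|\mu-\mu_0|+|p-p_0|+|u-u_0|<\kappa\qquad\text{on }\T^2.
\]
\end{theorem}

\begin{remark}
The velocity vanishes at $z=0$ and $z=\pi$. Thus these solutions are also standing waves in a closed tube with rigid ends and no forcing.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{precise}]
For each $z$, $p_0$ is a fixed convex combination of $p_-$ and $p_+$. Each of these reaches $(1-\alpha)^{-\gamma}$, and both equal $1$ when $X=0$. Hence
\[
\max_tp_0\big/\min_tp_0\ge\tfrac12(1-\alpha)^{-\gamma}.
\]
By Lemma \ref{generic} we may choose $\alpha$ so that the right side exceeds $A^\gamma$. For small $\kappa$, \eqref{change} gives the first assertion. At a point with $\mu_0(z)>0$ we have $u_0=X'$, while $\tau\to0$ as $\kappa\to0$. This gives the second.
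\end{proof}

\subsection{Approximate solutions}

We take
\[
k=k_0+\eps,\qquad\mu=\mu_0+\eps,
\]
and expand in powers of $\eps$. The following lemma is the only place where Assumption \ref{nd} is used.

\begin{lemma}\label{linear}
Let $f_1$ and $f_2$ be smooth, of types $(-,+)$ and $(-,-)$. The system
\begin{equation}\label{lin0}
w_z+k_0\big(g(p_0)\psi_t\big)_t=f_1,\qquad\psi_z+\mu_0w=f_2
\end{equation}
has a smooth solution with $\psi$ of type $(-,+)$ and $w$ of type $(-,-)$. If $f_1=f_2=0$, every distributional solution $(\psi,w)\in H^1\times L^2$ of these types vanishes.
\end{lemma}

\begin{proof}
We write $\equiv$ for equality up to smooth terms determined linearly by $f_1,f_2$, and put $g_\pm=g(p_\pm)$. The second equation gives $\psi\equiv\psi_-(t)$ on $[0,1]$ and $\psi\equiv\psi_+(t)$ on $[2,\pi]$. Since $w$ is odd about $0$ and $\pi$, the first gives
\[
w\equiv-(g_-\psi_-')'\equiv(g_+\psi_+')'\qquad\text{for }1\le z\le2.
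\]
Integrating the second equation over $[1,2]$, we find that \eqref{lin0} is equivalent to
\begin{equation}\label{ode}
m(g_-\psi_-')'\equiv\psi_+-\psi_-,\qquad m(g_+\psi_+')'\equiv\psi_--\psi_+.
\end{equation}
This is a self-adjoint system of ordinary differential equations for odd periodic functions. Its distributional solutions are smooth. By the Fredholm alternative it suffices to show that its kernel is trivial.

Given an element of the kernel, define $\dot\ell$ and $\dot X$ by $\dot\ell\pm\dot X=-g_\mp\psi_\mp'$. Then $\dot\ell$ is constant, $\dot X$ is even, and
\[
m\dot X''=\psi_-'-\psi_+'=-\frac{\dot\ell+\dot X}{g_-}+\frac{\dot\ell-\dot X}{g_+}.
\]
This is the variational equation of \eqref{piston}. So $\dot X$ is the derivative of $X$ in some direction $(\dot\ell,\dot\alpha)$. As $\dot X$ is $2\pi$-periodic, the derivative of $T$ in this direction is zero. The derivative of $P$ is then the mean of $\psi_-'$, which is also zero. Assumption \ref{nd} gives $\dot\ell=\dot\alpha=0$. Hence $\psi_\pm'=0$, and $\psi_\pm=0$ by oddness.
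\end{proof}

Fix a large integer $\nu$, to be chosen at the end of the proof. Starting from \eqref{limit} and applying Lemma \ref{linear} at each order, we obtain
\[
\varphi^\eps=\sum_{i<\nu}\eps^i\varphi_i,\qquad u^\eps=\sum_{i<\nu}\eps^iu_i,\qquad p^\eps=\varphi^\eps_t,
\]
with $\varphi^\eps-\bar pt$ of type $(-,+)$, such that
\begin{equation}\label{approx}
u^\eps_z-k\,v(p^\eps)_t=\eps^\nu r_1,\qquad\varphi^\eps_z+\mu u^\eps=\eps^\nu r_2.
\end{equation}
Here $r_1,r_2$ are smooth in $(t,z,\eps)$ up to $\eps=0$.

We use the following conventions. Constants $c,C$ and the required smallness of $\eps$ may depend on $\nu$. The letter $B$ denotes bounds of the form $C\eps^{-a}$ with \emph{$a$ independent of $\nu$}. A family of functions is \emph{moderate} if, for some $a\ge1$ independent of $\nu$, its derivatives of every order $i$ in all variables, including $\eps$, are $O(\eps^{-a(1+i)})$. It is \emph{negligible} if it equals $\eps^\nu$ times a moderate family.

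By the chain rule, products and compositions of moderate families are moderate. So are their real powers when they are bounded below by $1/B$, and the inverses of moderate diffeomorphisms with Jacobian at least $1/B$. By \eqref{approx}, the error $F=\eps^\nu((r_2/\mu)_z-r_1)$ of $\varphi^\eps$ in \eqref{F} is negligible.

\section{Periodic solutions of the full Euler equations}

In this section we prove Theorem \ref{precise}. We straighten the characteristics in Subsection \ref{s31}, choose $\eps$ in Subsection \ref{s32}, and remove the error in Subsection \ref{s33}.

\subsection{Characteristic coordinates}\label{s31}

The characteristics of \eqref{sys} are $dt=\pm\sigma\,dz$, where
\[
\sigma=\sqrt{k\mu\,g(p)}.
\]
For $\delta>0$ we seek coordinates $(s,y)$ in which they are the integral curves of
\[
\partial_\pm=\partial_y\pm\delta\partial_s.
\]
We treat the coordinates as unknowns. A map $Z=(t,z,\varphi)$ of $(s,y)$ is \emph{admissible} if $t-s$ and $\varphi-\bar pt$ have type $(-,+)$, $z-y$ has type $(+,-)$, and
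\[
J=t_sz_y-t_yz_s>0.
\]
Then $(t,z)$ is a local diffeomorphism of $\T^2$ homotopic to the identity, hence a diffeomorphism. With
\[
\partial_t=J^{-1}(z_y\partial_s-z_s\partial_y),\qquad\partial_z=J^{-1}(t_s\partial_y-t_y\partial_s),
\]
the quantities $p$, $\sigma$, $F$ and $\cL$ are expressed through $Z$ and its derivatives. We want to solve
\begin{equation}\label{FG}
F=0,\qquad G:=\pp t-\sigma\,\pp z=0.
\end{equation}
The other family needs no separate equation, since by symmetry
\[
G^-:=\pn t+\sigma\,\pn z\quad\text{satisfies}\quad G^-(s,y)=-G(s,-y).
\]

Define
\begin{equation}\label{L}
Y=\frac\sigma\mu,\qquad V=\frac{\pp\pn\sqrt Y}{\sqrt Y},\qquad L=\delta^2\partial_s^2-\partial_y^2+V,
\end{equation}
and $\cM\psi=-(\delta J)^{-1}\sqrt Y\,L(\sqrt Y\psi)$. The potential $V$ has type $(+,+)$. The operators $L$ and $\cM$ always act on functions of type $(-,+)$.

\begin{lemma}\label{ident}
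Let $Z$ be admissible.

(a) The difference $\cL-\cM$ is a second order operator whose coefficients are linear combinations of $G$, $G^-$ and their first derivatives. The factors in these combinations are polynomials in $\delta$, $1/(\delta J)$, $1/\mu$, $\sigma$, $\nabla t$, $\nabla z$ and their first derivatives.

(b) Let $W=W^+\pp+W^-\pn$ be a vector field and $\dot Z=WZ+(0,0,\psi)$. Let $k$ and $\mu$ both vary by a constant $\dot e$, and denote the corresponding partial derivatives by $F_e$ and $\sigma_e$. For fixed $\delta$, the variations of $F$ and $G$ are
\begin{align}
\dot F&=WF+\cL\psi+F_e\dot e,\label{dF}\\
\dot G&=WG+G\,\pp W^++(G^--2\sigma\,\pn z)\,\pp W^--(\sigma_p\,\partial_t\psi+\sigma_e\dot e)\,\pp z.\label{dG}
\end{align}
\end{lemma}

\begin{proof}
(a) Put $\Gamma=\frac12(G\pn-G^-\pp)$. A direct calculation gives
\[
\delta J(\partial_z\pm\sigma\partial_t)=\sigma(\partial_\mp z)\partial_\pm+\Gamma,\qquad\delta J=\sigma\,\pp z\,\pn z+\Gamma z.
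\]
In the variables $(s,y)$, $\delta J\cL$ is the divergence form operator associated with the quadratic form
\[
\frac{\delta J}{\mu}(\partial_z\psi+\sigma\partial_t\psi)(\partial_z\psi-\sigma\partial_t\psi).
\]
Up to terms containing $\Gamma$, this form equals $Y\pp\psi\,\pn\psi$. The operator associated with the latter is
\[
\partial_y(Y\psi_y)-\delta^2\partial_s(Y\psi_s)=-\sqrt Y\,L(\sqrt Y\psi).
\]

(b) The variation $WZ$ is an infinitesimal reparametrization. Under it, the function $F$ and the form $\omega=dt-\sigma\,dz$ change by their Lie derivatives. Thus $G=\omega(\pp)$ changes by $WG+\omega([\pp,W])$, and $\omega(\pn)=G^--2\sigma\pn z$. The variations $\psi$ and $\dot e$ leave $t$ and $z$ fixed, and give the remaining terms.
\end{proof}

\begin{lemma}\label{coord}
There are numbers $\delta(\eps)$ and a moderate family of admissible maps $Z^\eps=(t,z,\varphi^\eps(t,z))$ for which $F$ and $G$ are negligible, $J\ge c$, $\pn z\ge c$, and
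\begin{equation}\label{delta}
c\sqrt\eps\le\delta\le C\sqrt\eps,\qquad\frac{\delta'(\eps)}{\delta(\eps)}=\frac{1+o(1)}{2\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Since $k_0\mu_0=0$, we have $\sigma=\sqrt\eps\,\tilde\sigma$ with $\tilde\sigma=\sqrt{(k_0+\mu_0+\eps)g(p^\eps)}$. Let $\langle\cdot\rangle$ denote the mean in $z$, so that $\langle\tilde\sigma\rangle\ge c$. Define periodic functions $h_i(t,z)$ by
\[
h_0=1/\langle\tilde\sigma\rangle,\qquad\partial_zh_{i+1}=(\tilde\sigma h_i)_t,\qquad\langle\tilde\sigma h_{i+1}\rangle=0.
\]
Each step is uniquely solvable because $\langle\tilde\sigma h_i\rangle$ does not depend on $t$. The $h_i$ inherit the following properties from $\tilde\sigma$:
\begin{itemize}
\item they are invariant under $(t,z)\mapsto(-t,-z)$;
\item a derivative of order $j$ in $(z,\eps)$, and of any order in $t$, is $O(\eps^{-j})$;
\item $\eps\partial_\eps h_i$ and its $t$-derivatives are $O(\sqrt\eps)$.
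\end{itemize}

Put $H_n=\sum_{i\le n}\eps^{i/2}h_i$. The form $H_{2\nu}\,dt+\sigma H_{2\nu-1}\,dz$ is closed. Its period in $z$ is $2\pi\sqrt\eps$. Its period in $t$ is $2\pi\bar H$, where $c\le\bar H\le C$ and $\eps\partial_\eps\bar H=O(\sqrt\eps)$. Let $\bar H\theta$ be its primitive that vanishes at the origin, and put $\delta=\sqrt\eps/\bar H$. Then \eqref{delta} holds, $\theta-t-\delta z$ is periodic, and $\theta_z-\sigma\theta_t$ is negligible. Moreover, $\theta_t$ and $\theta_z/\sigma$ lie between two positive constants.

Let $\bar\theta(t,z)=\theta(t,-z)$, and define $(s,y)$ by $s+\delta y=\theta$ and $s-\delta y=\bar\theta$. Then $s-t$ has type $(-,+)$ and $y-z$ has type $(+,-)$. The Jacobian of $(s,y)$ is
\[
(\theta_z\bar\theta_t-\theta_t\bar\theta_z)/(2\delta),
\]
which is comparable to $\sigma/\delta\in[c\sqrt\eps,C]$. The inverse map therefore defines a moderate admissible $Z^\eps$ with $J\ge c$ and $\pn z=J\theta_t\ge c$. Finally $\pp\bar\theta=0$, so
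\[
G=-(\bar\theta_z+\sigma\bar\theta_t)\,\pp z/\bar\theta_t
\]
is negligible.
\end{proof}

\subsection{The small divisors}\label{s32}

In this subsection $L$ is the operator \eqref{L} for $Z^\eps$. Its potential is moderate, but large. Its principal part multiplies $\sin ns\,\cos jy$ by $j^2-\delta^2n^2$. We write $\xi=(n,j)$.

\begin{proposition}\label{gap}
There is $b>0$, independent of $\nu$, with the following property. Let $\nu\ge6b$, let $\eps_0$ be sufficiently small, and put $N=\eps_0^{-b}$. Then for some $\eps\in[\eps_0,2\eps_0]$,
\begin{equation}\label{goal}
|\delta n-j|\ge\frac1{Nn}\quad(n\ge1,\ j\in\mathbb Z),\qquad\|L^{-1}\|_{L^2\to L^2}\le N^3.
\end{equation}
\end{proposition}

\begin{proof}
Let $\eta=1/100$. Only finitely many bounds $B$ occur below, and their exponents do not depend on $b$. We choose $b$ so large that each of them is $o(N^{\eta/2})$ as $\eps_0\to0$.

\smallskip
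\noindent\underline{\bf 1) Eigenvalues at low frequency}.
We first work in the variables $(t,z)$. Let $\cV$ be the space of sums $\sum_{n\le N^{1+\eta}}\psi_n(z)\sin nt$ with even $\psi_n\in H^1$. Define
\[
\fa(\psi)=\int_{\T^2}k\,g(p^\eps)\psi_t^2,\qquad\fb(\psi)=\int_{\T^2}\psi_z^2/\mu.
\]
The form of $\cL$ is $\fa-\fb$. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $\fb$ relative to $\fa$ on $\cV$. By the min-max principle they are Lipschitz in $\eps$, with $|\lambda_i'|\le C\lambda_i/\eps$. Since $\fb\ge c\|\psi_z\|^2$ and $\fa\le CN^{2+2\eta}\|\psi\|^2$, at most $CN^{2+2\eta}$ of them are ever below $2$.

We claim that for small $\eps_0$ and almost every $\eps$,
\begin{equation}\label{mono}
\lambda_i'\le-1\qquad\text{whenever}\qquad|\lambda_i-1|\le\eps_0.
\end{equation}
First order perturbation theory \cite{Kato} gives, almost everywhere, an eigenfunction $\psi$ with $\fa(\psi)=1$ such that, with $w=-\psi_z/\mu$,
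\[
\lambda_i'=(\partial_\eps\fb-\lambda_i\partial_\eps\fa)(\psi)\le-\|w\|^2-c\|\psi_t\|^2+C.
\]
Suppose that \eqref{mono} fails along a sequence $\eps_0\to0$. Then $w$ is bounded in $L^2$ and $\psi$ in $H^1$. Choose a smooth even function $0\le\chi(z)\le1$ that equals $1$ on $\operatorname{supp}\mu_0$ and $0$ on $\operatorname{supp}k_0$. Testing the eigenvalue equation with $\chi\psi$ gives
\[
\int\chi\mu w^2=\int\chi'\psi w+\lambda_i\eps\int\chi\,g(p^\eps)\psi_t^2.
\]
Hence $\lambda_i=\int\mu w^2\le C\|\psi\|+O(\eps)$, and $\|\psi\|\ge c$. By Rellich's theorem, a subsequence has a weak limit $(\psi,w)$ with $\psi\ne0$. Since $N\to\infty$ and $\lambda_i\to1$, this limit solves \eqref{lin0} with $f_1=f_2=0$. This contradicts Lemma \ref{linear} and proves \eqref{mono}.

By \eqref{mono}, the set of $\eps$ for which some $\lambda_i$ is within $2N^{-2-3\eta}$ of $1$ has measure $O(N^{-\eta})$. By \eqref{delta} we may use $\delta$ as the parameter. It ranges over an interval of length at least $c\sqrt{\eps_0}$. The set of $\delta\in(0,1)$ with $|\delta-j/n|<N^{-\eta}n^{-2}$ for some $j$ and some $n\le N^2$ has measure $O(N^{-\eta}\log N)$.

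Choose a point in the middle half of the range that avoids both sets. Let $I_0$ be the closed interval of length $l_0=N^{-2-5\eta}$ centered there. For all $\delta\in I_0$,
\begin{equation}\label{I0}
|\lambda_i-1|\ge N^{-2-3\eta}\quad\text{for all }i,\qquad
\Big|\delta-\frac jn\Big|\ge\frac{N^{-\eta}}{2n^2}\quad\text{for }n\le N^{1+2\eta}.
\end{equation}

\smallskip
\noindent\underline{\bf 2) The low frequency estimate}.
We show that for $\delta\in I_0$, every trigonometric polynomial $f(s,y)$ of type $(-,+)$ with frequencies $|\xi|\le8N$ satisfies
\begin{equation}\label{low}
\|f\|_{H^1}\le N^{2+4\eta}\|Lf\|.
\end{equation}
By \eqref{I0}, $|\lambda_i-1|\ge\frac13N^{-2-3\eta}(1+\lambda_i)$. Also $(\fa+\fb)(\psi)\ge c\eps\|\psi\|_{H^1}^2$. Expansion in eigenfunctions therefore gives
\[
\|\psi\|_{H^1}\le BN^{2+3\eta}\|\cL\psi\|\qquad\text{for smooth }\psi\in\cV.
\]
Now regard $\psi=f/\sqrt Y$ as a function of $(t,z)$, and let $\Pi\psi$ be its projection on $\cV$. Taking $i=6/\eta$, we have
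\[
\|\psi-\Pi\psi\|_{H^2}\le N^{-(1+\eta)i}\|\psi\|_{H^{i+2}}\le BN^{-4}\|f\|.
\]
By Lemma \ref{ident}(a), $\|\cL\psi\|\le B(\|Lf\|+\eps^\nu N^2\|f\|)$, and $\eps^\nu\le CN^{-6}$. Applying the estimate on $\cV$ to $\Pi\psi$, we get
\[
\|f\|_{H^1}\le BN^{2+3\eta}\big(\|Lf\|+N^{-4}\|f\|\big).
\]
The last term can be absorbed, and \eqref{low} follows.

\smallskip
\noindent\underline{\bf 3) A Cantor set of rotation numbers}.
A closed interval of length $l$ contains at most one rational with denominator less than $l^{-1/2}$. Divide the interval into eight equal parts. Discard the two end parts, and the at most three parts at distance less than $l/8$ from that rational. Keep two of the others. Their points are at distance at least $l/8$ from every rational with denominator less than $l^{-1/2}$.

Starting from $I_0$ and repeating, we obtain a Cantor set $\mathcal C$ whose intervals of generation $i$ have length $l_i=8^{-i}l_0$. Let $\delta\in\mathcal C$. If $l_{i-1}^{-1/2}\le n<l_i^{-1/2}$, then $|\delta-j/n|\ge l_i/8\ge1/(64n^2)$. If $N^{1+2\eta}<n<l_0^{-1/2}$, then $|\delta-j/n|\ge l_0/8\ge N^{-\eta}/(8n^2)$. Together with \eqref{I0}, this gives
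\begin{equation}\label{dio}
|\delta n-j|\ge N^{-2\eta}/n\qquad\text{for }\delta\in\mathcal C,\ n\ge1,\ j\in\mathbb Z.
\end{equation}

\smallskip
\noindent\underline{\bf 4) Eigenvalues at high frequency}.
For $R=N,2N,4N,\dots$, let $L^R$ be the symmetric matrix obtained by compressing $L$ to the frequencies $R/2\le|\xi|\le4R$. We find $\delta\in\mathcal C$ such that
\begin{equation}\label{high}
\text{no }L^R\text{ has an eigenvalue in }[-N^{-26\eta},N^{-26\eta}].
\end{equation}

A unit eigenvector $f$ of $L^R$ with eigenvalue in $[-1,1]$ satisfies $\|f_y\|^2\le\delta^2\|f_s\|^2+B$. Hence $\|f_s\|^2\ge R^2/16$, and
\[
(\partial_\delta L^Rf,f)\le-\delta R^2/8+B\le-N^{-\eta}R^2.
\]
So each ordered eigenvalue violates \eqref{high} on at most one interval of $\delta$, of length at most $2N^{-25\eta}R^{-2}$. We call these intervals \emph{bad}.

Let $I$ be an interval of the construction with $|I|\le R^{-2}$, and pick $\delta_*\in I\cap\mathcal C$. For $\delta\in I$, the matrix $L^R$ differs in norm by at most $B$ from the diagonal matrix with entries $j^2-\delta_*^2n^2$. By the min-max principle, the number of bad intervals of $L^R$ that meet $I$ is at most the number of its frequencies with $|j^2-\delta_*^2n^2|\le B$. These satisfy $|\delta_*n-j|\le B/R$. By \eqref{dio}, any two of them have $|n-n'|\ge N^{-2\eta}R/B$. So there are at most $N^{3\eta}$ of them.

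Let $d$ be the integer with $N^{4\eta}\le2^d<2N^{4\eta}$. We choose nested intervals of generations $0,d,2d,\dots$. Given the current interval $I$, consider those $R$ with
\[
|I|\le R^{-2}<8^d|I|.
\]
There are at most $2d$ of them. Every $R\ge N$ is considered at some stage, since $N^{-2}<8^dl_0$. The corresponding bad intervals have length at most $2N^{-25\eta}8^d|I|<8^{-d}|I|$. Each therefore meets at most two of the $2^d$ descendants of $I$ that lie $d$ generations later. Since $4dN^{3\eta}<2^d$, one descendant meets none, and we choose it. The common point $\delta$ of the chosen intervals lies in $\mathcal C$ and satisfies \eqref{high}.

\smallskip
\noindent\underline{\bf 5) Patching}.
Let $f$ be a trigonometric polynomial of type $(-,+)$. Let $f_1$ be its part with $|\xi|\ge N$, and $f_2$ its part with $N/4\le|\xi|<N$. Put $Q=\|Lf\|+N^{-4}\|f\|$.

Let $\chi_R$ be the radial, piecewise linear Fourier multiplier that equals $1$ for $R\le|\xi|\le2R$ and vanishes outside $R/2\le|\xi|\le4R$. Its commutator with $L$ has kernel $\hat V(\xi-\xi')(\chi_R(\xi')-\chi_R(\xi))$, and so has norm at most $B/R$. Frequencies $|\xi'|<N/4$ contribute only when $|\xi-\xi'|\ge R/4$. Thus
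\[
\|[L,\chi_R]f\|\le BR^{-1}(\|f_1\|+\|f_2\|)+BR^{-4}\|f\|.
\]
We apply \eqref{high} to $\chi_Rf$ and sum the squares over $R$. This gives
\begin{equation}\label{pa}
\|f_1\|\le N^{27\eta}\big(Q+N^{-1}\|f_1\|+N^{-1}\|f_2\|\big).
\end{equation}
Next let $\chi$ be a multiplier of the same kind that equals $1$ for $|\xi|\le4N$ and vanishes for $|\xi|\ge8N$. Then $\|[L,\chi]f\|\le BN^{-1}\|f_1\|+BN^{-4}\|f\|$, and \eqref{low} gives
\begin{equation}\label{pb}
\|\chi f\|_{H^1}\le N^{2+5\eta}\big(Q+N^{-1}\|f_1\|\big).
\end{equation}
Since $\|f_2\|\le4N^{-1}\|\chi f\|_{H^1}$, inserting \eqref{pb} into \eqref{pa} yields
\[
\|f_1\|\le5N^{32\eta}(Q+N^{-1}\|f_1\|),
\]
and so $\|f_1\|\le N^{33\eta}Q$. Then $\|f\|\le\|f_1\|+\|\chi f\|\le3N^{2+5\eta}Q$, which implies $\|f\|\le N^3\|Lf\|$.

Finally, $L$ is a bounded symmetric perturbation of a real diagonal operator. It is therefore self-adjoint, with the trigonometric polynomials as a core. This proves \eqref{goal}.
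\end{proof}

\subsection{Newton's method}\label{s33}

Fix $\eps$ and $\delta$ as in Proposition \ref{gap}. From now on $N$ is one of the bounds $B$, and $\delta$ does not change. We allow $k=k_0+e$ and $\mu=\mu_0+e$, with an unknown $e$ near $\eps$. Its role is to keep the rotation number equal to $\delta$. The relevant coefficient is
\begin{equation}\label{twist}
\cT=\frac1{4\pi^2}\int_{\T^2}\frac{(\sigma_p\,\partial_t\psi_1+\sigma_e)\,\pp z}{2\sigma\,\pn z}\,ds\,dy,\qquad\psi_1=-\cM^{-1}F_e.
\end{equation}
After an integration by parts, $\cT$ is defined for $\psi_1\in L^2$.

\begin{lemma}\label{tw}
If $\nu$ is large, then $\cT\ge2$ at $(Z^\eps,\eps)$.
\end{lemma}

\begin{proof}
Write $\partial_\eps Z^\eps=WZ^\eps+(0,0,\psi)$, with $W$ and $\psi$ moderate. We differentiate the negligible families $F$ and $G$ with respect to $\eps$. By \eqref{dF} and Lemma \ref{ident}(a), $\cM\psi+F_e$ is negligible, so $\|\psi-\psi_1\|\le B\eps^\nu$. In \eqref{dG} we must add the contribution of $\delta(\eps)$, which is
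\[
\delta'(t_s-\sigma z_s)=\frac{\delta'}{2\delta}\,(2\sigma\,\pn z+G-G^-).
\]
Divide by $2\sigma\pn z$ and average over $\T^2$. The term $\pp W^-$ drops out, and we get $|\cT-\delta'/(2\delta)|\le B\eps^\nu$. Now use \eqref{delta}.
\end{proof}

We next make the data analytic. Let $a$ be an exponent for which $Z^\eps$ is moderate. Replace $k_0$, $\mu_0$, $t-s$, $z-y$ and $\varphi-\bar pt$ by their Fourier partial sums of degree $\eps^{-2a}$. This preserves the symmetries, and changes each $C^i$ norm by less than any power of $\eps$. Call the new map $Z_0$. From now on $k_0,\mu_0$ denote the truncated functions.

Let $|\cdot|_{\rho,i}$ be the $C^i$ norm on the complex strip $|\operatorname{Im}s|,|\operatorname{Im}y|\le\rho$. Put $\rho_0=\eps^{b_1}$. For $\rho\le\rho_0$, let $\cU_\rho$ be the set of pairs $(Z,e)$, with $e$ real and $Z$ admissible and holomorphic in the strip, such that
\[
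|Z-Z_0|_{\rho,7}+|e-\eps|\le\rho_0.
\]
The derivatives of our trigonometric polynomials are bounded by $B$ in the strip of width $\eps^{2a}$. Hence, on $\cU_\rho$, the derivatives of $Z$ up to order seven at a complex point are within $B\rho_0$ of those of $Z^\eps$ at its real part. We can therefore fix $b_1$, independent of $\nu$, so that the following hold on every $\cU_\rho$.
\begin{enumerate}
\item[(i)] The real parts of $k$, $\mu$, $p$, $J$ and $\pn z$ are at least $1/B$. All the coefficients above are holomorphic and bounded by $B$, and $|V|_{\rho,4}\le B$. As functions of $e$ and of the $2$-jet of $Z$, $F$ and $G$ have first and second derivatives bounded by $B$.
\item[(ii)] On the real torus, $\|L^{-1}\|\le2N^3$ and $\cT\ge1$.
\item[(iii)] For $0<r<\rho$, we have $|L^{-1}h|_{\rho-r,0}\le Br^{-1}|h|_{\rho,0}$.
\end{enumerate}
Property (ii) follows from Proposition \ref{gap}, Lemma \ref{tw} and the resolvent identity, because $V$ and the other coefficients change by at most $B\rho_0$.

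To see (iii), let $\Lambda$ be the multiplier $e^{\rho(|n|+|j|)}$. Then
\[
\|\Lambda L\Lambda^{-1}-L\|\le\sum_\xi|\hat V(\xi)|\big(e^{\rho(|n|+|j|)}-1\big)\le C\rho\,|V|_{\rho,4}\le\frac1{4N^3}.
\]
So $\|\Lambda L^{-1}h\|\le4N^3\|\Lambda h\|\le B|h|_{\rho,0}$, and the Cauchy--Schwarz inequality gives (iii).

The error of $Z_0$ is also small in a complex strip. Indeed, $F$ and $G$ at $(Z_0,\eps)$ are at most $B\eps^\nu$ on the real torus, and at most $B$ in the strip of width $\rho_0$. By the three lines theorem,
\begin{equation}\label{E0}
|F|_{\rho_0/2,0}+|G|_{\rho_0/2,0}\le B\eps^{\nu/2}\qquad\text{at }(Z_0,\eps).
\end{equation}

\begin{lemma}\label{step}
There is an absolute constant $q$ with the following property. Let $(Z,e)\in\cU_\rho$, $E=|F|_{\rho,0}+|G|_{\rho,0}$ and $0<r<\rho$. Then there is a correction $(\dot Z,\dot e)$, real on the real torus and preserving the symmetries, with
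\[
|\dot Z|_{\rho-r,7}+|\dot e|\le Br^{-q}E.
\]
If the corrected pair lies in $\cU_{\rho-r}$, its error in the strip of width $\rho-r$ is at most $Br^{-2q}E^2$.
\end{lemma}

\begin{proof}
Put $\psi=-\cM^{-1}F+\dot e\,\psi_1$, and consider the equation
\begin{equation}\label{W}
\pp W^-=\frac{G-(\sigma_p\,\partial_t\psi+\sigma_e\dot e)\,\pp z}{2\sigma\,\pn z}.
\end{equation}
The mean of the right side is an affine function of $\dot e$ with slope $-\cT$. By (ii) we can choose $\dot e$ so that it vanishes. We then solve \eqref{W} by Fourier series, with $W^-$ of mean zero. By \eqref{goal}, the divisors satisfy $|j+\delta n|\ge1/(N|\xi|)$.

The right side of \eqref{W} is even under $(s,y)\mapsto(-s,-y)$, so $W^-$ is odd. Set $W^+(s,y)=-W^-(s,-y)$. The field $W=W^+\pp+W^-\pn$ is then invariant under both reflections, and $\dot Z=WZ+(0,0,\psi)$ has the required symmetries. The bound on $(\dot Z,\dot e)$ follows from (i)--(iii), the bound on the divisors, and Cauchy's estimates.

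By Lemma \ref{ident}(b),
\[
F+\dot F=WF+(\cL-\cM)\psi,\qquad G+\dot G=WG+G\,\pp W^++G^-\pp W^-.
\]
By Lemma \ref{ident}(a), each term on the right contains a factor from $(F,G)$ and a factor from $(W,\psi)$. Each is thus at most $Br^{-2q}E^2$, after increasing $q$. By (i), the Taylor remainder obeys the same bound.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{precise}]
Starting from $(Z_0,\eps)$, apply Lemma \ref{step} on the strips of width $\frac14\rho_0(1+2^{-i})$, $i\ge0$. Powers of $1/\rho_0$ are bounds of the form $B$. So there is one bound $B_*\ge1$ of that form such that, as long as the iterates stay in the sets $\cU_\rho$, the errors satisfy
\[
E_{i+1}\le B_*4^{qi}E_i^2,
\]
and the $i$th correction is at most $B_*2^{qi}E_i$. Put $D_i=B_*4^{q(i+1)}E_i$. Then $D_{i+1}\le D_i^2$, the $i$th correction is at most $D_i$, and $D_0\le B\eps^{\nu/2}$ by \eqref{E0}.

No exponent in a bound $B$ depends on $\nu$. We now fix $\nu$ so large, and then $\eps_0$ so small, that $2D_0\le\rho_0$. The sum of the corrections is at most $2D_0$, so by induction the iteration never leaves the sets $\cU_\rho$. It converges in the strip of width $\rho_0/4$ to a solution $(Z,e)$ of \eqref{FG}.

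The map $(t,z)$ is a real-analytic diffeomorphism of $\T^2$. Hence $\varphi$, as a function of $(t,z)$, is a real-analytic solution of \eqref{F}, and $k=k_0+e$ and $\mu=\mu_0+e$ are positive trigonometric polynomials. The functions $p=\varphi_t$ and $u=-\varphi_z/\mu$ solve \eqref{sys} and have the stated types. By \eqref{approx}, they differ from $p^\eps$ and $u^\eps$ by at most $B\eps^{\nu/2}$, which is $O(\eps)$ if $\nu$ was fixed large enough. They therefore differ from $p_0$ and $u_0$ by $O(\eps)$. Since $\eps_0$ can be arbitrarily small, the proof is complete.
\end{proof}

\subsection{Further discussion}

The equation $G=0$ explains why these flows do not break. Both families of characteristics are analytically conjugate to linear flows on the torus. Neighboring characteristics approach each other and separate again, and their distance remains comparable to its initial value for all time.

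There is no conflict with the blowup theorems of \cite{CYZ,CPZ}. Their thresholds grow with the derivatives of the entropy, which are large here. Theorem \ref{main} shows that a blowup criterion for periodic data cannot rest on the size of the pressure ratio or of the Mach number alone.

We have not classified the global periodic solutions, and we make no claim that ours are stable. In our construction the oscillation of $S$ is of order $\log(1/\eps)$. We do not know the largest compression ratio that a prescribed entropy profile can sustain.

\appendix
\section{General pressure laws and several pistons}

Let $v$ be real-analytic on an interval, with $v>0$ and $g=-v'>0$. Then \eqref{sys} describes a gas whose specific volume is a function of $S$ times $v(p)$. Consider $n+1$ chambers with weights $K_0,\dots,K_n>0$, separated by pistons of masses $m_1,\dots,m_n$, where $n\ge1$. With the convention $1/m_0=1/m_{n+1}=0$, the pressures obey
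\begin{equation}\label{chain}
K_i\,v(p_i)''=\frac{p_i-p_{i+1}}{m_{i+1}}+\frac{p_i-p_{i-1}}{m_i},\qquad0\le i\le n.
\end{equation}
Call an even $2\pi$-periodic solution \emph{nondegenerate} if
\begin{equation}\label{chainlin}
K_i\big(g(p_i)\psi_i'\big)'=\frac{\psi_{i+1}-\psi_i}{m_{i+1}}+\frac{\psi_{i-1}-\psi_i}{m_i}
\end{equation}
has no nonzero odd $2\pi$-periodic solution.

\begin{theorem}
Let $(p_i)$ be a nondegenerate solution of \eqref{chain}. Let $k_0,\mu_0\ge0$ be smooth, even and $2\pi$-periodic. Suppose that on $[0,\pi]$ they consist of alternating bumps with disjoint supports and integrals $K_0,m_1,K_1,\dots,m_n,K_n$. Then for every $\kappa>0$ there are positive trigonometric polynomials $k,\mu$ within $\kappa$ of $k_0,\mu_0$, and a real-analytic solution of \eqref{sys} on $\T^2$ with $|p-p_i|<\kappa$ on the $i$th bump of $k_0$.
\end{theorem}

\begin{proof}
Averaging \eqref{chain} shows that the $p_i$ have a common mean. Summing it shows that $\sum K_iv(p_i)'=0$. As in \eqref{p0}, interpolate the $p_i$ across the pistons linearly in $\int_0^z\mu_0$, and obtain the velocity by integrating the first equation of \eqref{limit} from $z=0$. This gives a solution of \eqref{limit} with the same symmetries as before.

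The reduction in the proof of Lemma \ref{linear} now leads to \eqref{chainlin} in place of \eqref{ode}, so that lemma holds by nondegeneracy. The rest of the proof of Theorem \ref{precise} uses only Lemma \ref{linear}, the disjointness of the supports, and the fact that $v$ is analytic with $v'<0$.
\end{proof}

\end{document}
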